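# Fuchsian groups and limit groups generate the free group factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every twisted group von Neumann algebra of a non-elementary Fuchsian group is isomorphic to $L(\mathbb F_\infty)$. This settles the remaining cases of the de la Harpe–Voiculescu conjecture, including the triangle groups, and identifies the factors of equivariant Berezin quantization. We also prove that $L(G)\cong L(\mathbb F_\infty)$ for every nonabelian limit group $G$. Both results rest on a general theorem: if a finitely generated nonamenable icc group $\Gamma$ has an unbounded $\ell^2$-cocycle with finite second moment, then $L(\Gamma)\cong L(\Gamma)*L(\mathbb F_\infty)$.

## 1. Introduction

Let $\pi_t$, $t>1$, be the projective representations of $PSL_2(\mathbb R)$ on the weighted Bergman spaces. For a Fuchsian group $\Gamma$, Nest and Rădulescu [NR] study Toeplitz index theory in the commutant $\mathcal A_t=\pi_t(\Gamma)'$. This is an amplification of a twisted group factor $L_\omega(\Gamma)$ [R98]. The basic question about these factors is what they are.

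### Previous results

De la Harpe and Voiculescu [HV] conjectured that $L(\Gamma)$ is the interpolated free group factor $L(\mathbb F_{1-\chi(\Gamma)})$ for every finitely generated non-elementary Fuchsian group.

- If $\Gamma$ is not cocompact, it is a free product of cyclic groups, and the conjecture follows from Dykema's work [D93].
- Shlyakhtenko [S26] proved it for cocompact groups of genus at least 2, and of genus 1 with at least two cone points. He showed that the commutator is freely complemented in $L(\mathbb F_2)$ and split the group along it. He left open genus 1 with one cone point, and all of genus 0. Triangle groups admit no splitting at all.
- OpenAI [O] proved that all the factors $L(\mathbb F_r)$, $1<r\le\infty$, are isomorphic. Further absorption and complementation results inside free group factors are in [X].

For general icc groups with $\beta_1^{(2)}(\Gamma)>0$, the factor $L(\Gamma)$ is prime [P]. It has no Cartan subalgebra under additional hypotheses, such as weak amenability [PV] or the existence of an algebraic unbounded derivation [DI].

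### New results

**Theorem A.** *Let $\Gamma<PSL_2(\mathbb R)$ be discrete and non-elementary. Then $L_\omega(\Gamma)\cong L(\mathbb F_\infty)$ for every $\omega\in Z^2(\Gamma,\mathbb T)$. For every $t>1$, the factor $\mathcal A_t$ is isomorphic to $L(\mathbb F_\infty)$ if $\Gamma$ has finite covolume, and to $L(\mathbb F_\infty)\bar\otimes B(\ell^2)$ otherwise.*

Since the $L(\mathbb F_r)$ are all isomorphic, this proves the de la Harpe–Voiculescu conjecture in full.

Let $\Gamma$ have a finite symmetric generating set $X$, with word length $|\cdot|$. A cocycle is a map $c:\Gamma\to\ell^2_{\mathbb R}(\Gamma)$ with $c(gh)=c(g)+gc(h)$. Call it a **Sobolev cocycle** if
$$\sum_{y\in\Gamma}|y|^2\,c(s)(y)^2<\infty\qquad(s\in X).$$

**Theorem B.** *Let $\Gamma$ be finitely generated, nonamenable and icc, with an unbounded Sobolev cocycle $c$. Put $H=\{g:c(g)=0\}$. For every $\omega$ there is an isomorphism*
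$$L_\omega(\Gamma)\longrightarrow L_\omega(\Gamma)*L(\mathbb F_\infty)$$
*that is the identity on $L_\omega(H)$.*

This is a von Neumann algebraic analogue of Stallings' theorem: a cohomology class produces a free splitting, although the group itself need not split. These factors therefore have no Cartan subalgebra, by [I, Corollary 1.5]. The hypothesis holds for finitely presented icc groups with $\beta_1^{(2)}>0$ and second Novikov–Shubin invariant greater than 2 (Proposition 3.4). I do not know whether the moment condition can be removed.

A group has a **cyclic hierarchy** if it is obtained from finitely generated free abelian groups by finitely many amalgams and HNN extensions over trivial or infinite cyclic subgroups. Limit groups have one [Se, §4].

**Theorem C.** *Let $G$ be a nonabelian limit group, or a nonabelian torsion-free hyperbolic group with a cyclic hierarchy. Then $L(G)\cong L(\mathbb F_\infty)$. If $w\in G$ generates its own centralizer, then $L(G)=W^*(u_w)*Q$ with $Q\cong L(\mathbb F_\infty)$.*

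I claim no priority for the last statement when $G$ is free; compare [S26, X].

### Methods and credit

The flow $\dot u_g=iS(c(g))u_g$ comes from [O], where the group is free and the equation is polynomial. So does the idea of using cocycles that are small on generators and large on a long word. The final Baire argument follows [S26]. We use no theorem from either paper.

There are three new ingredients.

1. We integrate cocycles of infinite support on arbitrary finitely generated groups (§2).
2. When $\beta_1^{(2)}<1$, the value of a small cocycle on a long word cannot be prescribed. We replace this step by an amplification argument (§3).
3. A flow of connections on the punctured hyperbolic plane removes the surface relation (§4). Its stability estimate is in the spirit of Yudovich's theorem on the Euler equation.

### Conventions

The algebra $L_\omega(\Gamma)$ is generated by unitaries with $u_e=1$, $u_gu_h=\omega(g,h)u_{gh}$ and $\tau(u_g)=0$ for $g\ne e$. Homomorphisms preserve traces, and $\langle x,y\rangle=\tau(y^*x)$. Distances and pointwise convergence refer to $\|\cdot\|_2$. We use Voiculescu's inequality [V] for freely independent elements of trace zero:
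$$\Big\|\sum y_i\Big\|\le 3\Big(\sum\|y_i\|^2\Big)^{1/2}.\tag{1}$$

## 2. Integrating a cocycle

Let $M=L_\omega(\Gamma)$, let $D$ be a tracial von Neumann algebra, and let $S=S^*\in D$ have trace zero. In $M*D$, the algebras $D_y=u_yDu_y^*$ are free. Let $B$ be the algebra they generate, so that $L^2(M*D)=\bigoplus_g L^2(B)u_g$. Put
$$S_y=u_ySu_y^*,\qquad S(\xi)=\sum_y\xi(y)S_y\quad(\xi\in\ell^2_{\mathbb R}\Gamma).$$
The sum converges in norm by (1), and $\|S(\xi)\|_2=\|S\|_2\|\xi\|_2$.

**Proposition 2.1.** *For every Sobolev cocycle $c$ there is a continuous one-parameter group of automorphisms $\alpha_t$ of $M*D$ that fixes $D$ pointwise, preserves each $L^2(B)u_g$, and satisfies*
$$\tfrac{d}{dt}\alpha_t(u_g)=\alpha_t\big(iS(c(g))u_g\big).$$

*Proof.* Let $\mathcal D$ be the algebraic free product of $\operatorname{span}\{u_g\}$ and $D$. The formulas $\delta(D)=0$ and $\delta(u_g)=iS(c(g))u_g$ define a $*$-derivation $\delta:\mathcal D\to M*D$.

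**Step 1: $T=-i\delta$ is symmetric.** Consider sequences $\mathbf x=(x_0,\dots,x_{n+1})$ in $\Gamma$ with $n\geq0$, $x_0=e$, and $x_j\ne x_{j+1}$ for $1\le j<n$. Let $H_{\mathbf x}$ be the closed span of the words $d_1\cdots d_nu_{x_{n+1}}$ with $d_j\in D_{x_j}\ominus\mathbb C$. Then $L^2(M*D)=\bigoplus H_{\mathbf x}$. With $\xi_j=c(x_{j+1})-c(x_j)$, the Leibniz rule gives
$$T(d_1\cdots d_nu_{x_{n+1}})=\sum_{j=0}^n d_1\cdots d_j\,S(\xi_j)\,d_{j+1}\cdots d_nu_{x_{n+1}}.$$
Expand each $S(\xi_j)$. The terms in which the inserted $S_y$ produces a reduced word define an insertion operator $\partial$. The other terms replace some $d_j$ by
$$\xi_{j-1}(x_j)S_{x_j}d_j+\xi_j(x_j)d_jS_{x_j}.$$
The trace-zero parts of these expressions define an operator $K$, bounded and self-adjoint on each $H_{\mathbf x}$. The scalar part deletes $d_j$, with coefficient
$$\big(c(x_{j+1})-c(x_{j-1})\big)(x_j)\;\tau(S_{x_j}d_j).$$
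This vanishes if $x_{j-1}=x_{j+1}$. Otherwise the remaining word is reduced, and the deletion is the adjoint of the corresponding insertion. Thus $T=\partial+\partial^\dagger+K$ is symmetric. It is bounded on each $H_{\mathbf x}$, so we may enlarge its domain to their algebraic direct sum without changing its closure.

**Step 2: a weighted estimate.** Let $d$ be the left-invariant word metric. Put
$$\ell_j(\mathbf x)=1+d(x_j,x_{j+1}),\qquad L(\mathbf x)=\sum_{j=0}^n\ell_j(\mathbf x).$$
Inserting $y$ in position $j$ increases $L$ by
$$\Delta_j(y)=1+d(x_j,y)+d(y,x_{j+1})-d(x_j,x_{j+1})\ge1.$$
The vector $\xi_j$ is a sum of $d(x_j,x_{j+1})$ vectors $zc(s)$, with $s\in X$ and $z$ on a geodesic from $x_j$ to $x_{j+1}$. For each such $z$ we have $\Delta_j(y)\le1+2d(z,y)$. The moment condition therefore gives a constant $C_0$ with
$$\|\Delta_j\xi_j\|_2\le C_0\,\ell_j(\mathbf x).\tag{2}$$

Suppose $|m(L,L')|\le\mu(L'-L)/\sqrt{LL'}$ for all positive integers $L<L'$. Define $\partial_m$ by multiplying the block of $\partial$ from $H_{\mathbf x}$ to $H_{\mathbf x'}$ by $m(L(\mathbf x),L(\mathbf x'))$.

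For fixed $\mathbf x'$, the insertions $(\mathbf x,j,y)$ producing it have distinct positions $j$, and $\ell_j(\mathbf x)\le\ell_j(\mathbf x')+\ell_{j+1}(\mathbf x')$. Their weights $\ell_j(\mathbf x)$ thus sum to at most $2L(\mathbf x')$. Cauchy–Schwarz with these weights, followed by (2), gives
$$\|\partial_m\eta\|^2\le2\mu^2\|S\|_2^2\sum_{\mathbf x}\frac{\|\eta_{\mathbf x}\|^2}{L(\mathbf x)}\sum_j\frac{\|\Delta_j\xi_j\|_2^2}{\ell_j(\mathbf x)}\le2\mu^2C_0^2\|S\|_2^2\|\eta\|^2.\tag{3}$$

**Step 3: $T$ is essentially self-adjoint.** Let $\chi_R$ be the diagonal operator $\max(0,1-R^{-1}\log L)$. By (3), $\partial\chi_R$ and $\chi_R\partial$ are bounded. Also $\|K|_{H_{\mathbf x}}\|\le2C_0\|S\|L(\mathbf x)$. Hence $\overline T\chi_R$ is bounded and everywhere defined.

Since $\log(L'/L)\le(L'-L)/\sqrt{LL'}$, estimate (3) also gives $\|[T,\chi_R]\|\le C/R$. If $T^*\eta=\pm i\eta$, then
$$\langle\chi_R\eta,\eta\rangle=|\operatorname{Im}\langle\overline T\chi_R\eta,\eta\rangle|\le C\|\eta\|^2/R.$$
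Letting $R\to\infty$ gives $\eta=0$. So $\alpha_t=e^{t\bar\delta}$ is a unitary group. It fixes $D$, commutes with $*$, and preserves each $L^2(B)u_g$.

**Step 4: $\alpha_t$ is multiplicative.** We have $\tau\circ\delta=0$. Hence $\tau(f(a)\delta a)=0$ for self-adjoint $a\in\mathcal D$ and polynomial $f$, and then for continuous $f$. For $f(x)=(x-1)_+$, the map $a\mapsto f(a)$ is $L^2$-continuous, so the identity extends to self-adjoint $a\in\operatorname{Dom}\bar\delta$.

If $a-\varepsilon\bar\delta a=b\le1$ with $\varepsilon$ real, it follows that
$$\|f(a)\|_2^2=\langle a-1,f(a)\rangle=\langle b-1,f(a)\rangle\le0.$$
The resolvents, and hence the $\alpha_t$, therefore preserve $\{a=a^*\le1\}$. So $\alpha_t$ restricts to a unital positive map of $M*D$.

Let $a,b\in\operatorname{Dom}\bar\delta$ be bounded, and let $z\in\mathcal D$. By approximation, $\bar\delta(bz)=\bar\delta(b)z+b\delta(z)$. Thus
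$$\tau(ab\,\delta z)=-\tau\big((\bar\delta(a)b+a\bar\delta(b))z\big).$$
Since $\bar\delta=-\delta^*$, the product $ab$ lies in the domain and obeys the Leibniz rule. For $a,b\in\mathcal D$, the function $\alpha_t(a)\alpha_t(b)$ therefore solves $\dot y=\bar\delta y$, and so equals $\alpha_t(ab)$. By continuity, $\alpha_t$ is an automorphism. ∎

## 3. Proof of Theorem B

### 3.1. Small cocycles with one large coefficient

**Lemma 3.1.** *There are a constant $K$, elements $k_n\to\infty$ of $\Gamma$, and Sobolev cocycles $c_n$ vanishing on $H$, such that*
$$c_n(g)\to0\quad(g\in\Gamma),\qquad\|c_n(k_n)\|_2\le K,\qquad c_n(k_n)(e)=1.$$

*Proof.* Regard the untwisted algebra $L(\Gamma)$ as a subspace of $\ell^2\Gamma$. Let $\mathcal Z\subset\ell^2_{\mathbb R}(\Gamma)^X$ be the closed span of the right translates of $c$. It consists of cocycles vanishing on $H$, and Sobolev cocycles are dense in it.

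The projection onto $\mathcal Z$ is a matrix over $L(\Gamma)$, and the right translates of its columns span $\mathcal Z$. By nonamenability the coboundaries form a closed subspace, which does not contain $c$. So some column $z\in\mathcal Z$ is not a coboundary. Its values lie in $L(\Gamma)$.

By Kesten's criterion, $\Delta=\sum_{s\in X}(1-s)$ is invertible. Put
$$h(g)=z(g)-(1-g)\Delta^{-1}\sum_{s\in X}z(s).$$
This is a nonzero cocycle with $\sum_sh(s)=0$. Rescale so that $\|h(s)\|\le1$ for $s\in X$.

For simple random walk $g_n$, the sequence $h_n=h(g_n)$ is a martingale with increments of operator norm at most 1. Thus $\mathbb E\|h_n\|_2^2=\gamma n$ for some $\gamma>0$. Expanding the fourth power gives
$$\mathbb E\|h_{n+1}\|_4^4\le\mathbb E\big(\|h_n\|_4^4+6\|h_n\|_2^2+4\|h_n\|_2+1\big).$$
Since $z-h$ is bounded in operator norm, there are $a,b>0$ such that, for large $n$,
$$\mathbb E\|z(g_n)\|_2^2\ge2an,\qquad\mathbb E\|z(g_n)\|_4^4\le bn^2.$$
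Some value $k_n$ of $g_n$ therefore satisfies $\|z(k_n)\|_2^2-\frac a{bn}\|z(k_n)\|_4^4\ge an$. It follows that
$$\|z(k_n)\|_2^2\ge an,\qquad\|z(k_n)\|_4^4\le ba^{-2}\|z(k_n)\|_2^4.$$

The cocycles $g\mapsto z(g)z(k_n)^*/\|z(k_n)\|_2^2$ belong to $\mathcal Z$ and have the three required properties. Approximate them by Sobolev cocycles in $\mathcal Z$ and rescale. The first and third properties force $k_n\to\infty$. ∎

### 3.2. An almost pure rotation

Put $M=L_\omega(\Gamma)$ and
$$\mathcal M=M*W^*(Z_1,Z_2,\dots)\cong M*L(\mathbb F_\infty),$$
where the $Z_j$ are free circular elements with $\|Z_j\|_2=1$, so $\|Z_j\|=2$. We use two standard facts about the Fock model [S99].

- We have $L^2(\mathcal M)=\bigoplus_{d\ge0}L^2(M)^{\otimes(d+1)}\otimes\mathcal K^{\otimes d}$, where $\mathcal K$ is the closed span of the $Z_j$ and $Z_j^*$. A real orthogonal transformation $O$ of the $Z_j$ defines an automorphism fixing $M$. It acts as $1\otimes O^{\otimes d}$ in degree $d$.
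- For unitaries $a,b\in M$, the substitution $Z_j\mapsto aZ_jb$ defines an automorphism fixing $M$ and the other generators.

Let $\mathcal G$ be the group of automorphisms of $\mathcal M$ that fix $L_\omega(H)$ pointwise. Let $\mathcal P$ be the set of weak limits
$$(\Phi,\xi)=\lim_n\,(\theta_n,\theta_n(x_n))\in B(L^2\mathcal M)\times L^2\mathcal M,$$
where $\theta_n\in\mathcal G$ tends to the identity pointwise on $M$, and the $x_n$ are unitaries of $M$ tending weakly to zero.

By metrizability and a diagonal argument, $\mathcal P$ is weakly compact. For $(\Phi,\xi)\in\mathcal P$, the contraction $\Phi$ is $M$-bimodular, and $\Phi Z_1$ and $\xi$ are orthogonal to $L^2(M)$. If an automorphism $\beta$ fixes $M$ pointwise and $a,b\in M$ are unitary, then
$$(\beta\Phi\beta^{-1},\;a\beta(\xi)b)\in\mathcal P.\tag{4}$$
To see this, use $\beta\theta_n\beta^{-1}$ and $ax_nb$.

**Lemma 3.2.** *For every $\rho\in(0,1)$ there is $(\Phi,\xi)\in\mathcal P$, with $\Phi Z_j=Z_j$ for all large $j$, such that the numbers $\lambda=1-\langle\Phi Z_1,Z_1\rangle$ and $\mu=\langle\xi,Z_1\rangle$ satisfy*
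$$|\mu|^2>2\rho\operatorname{Re}\lambda>0.$$

*Proof.* First work in $M*W^*(Z)$, with one circular element. Put $x=u_{k_n}$ and $Y=Zx^*$. Apply Proposition 2.1 to $c_n$, with $D=W^*(Y)$ and $iS=Y-Y^*$. Since $\alpha_t(Z)=Y\alpha_t(x)$, we have
$$\|\delta x\|_2\le\sqrt2K,\qquad\|\alpha_tZ-Z\|_2\le3K|t|,\qquad\langle\delta x,Z\rangle=c_n(k_n)(e)=1.$$
Consequently, uniformly in $n$,
$$A_t:=\langle\alpha_tx,x\rangle=1+O(t),\qquad B_t:=\langle\alpha_tx,Z\rangle=\int_0^t\langle\delta x,\alpha_{-r}Z\rangle\,dr=t+O(t^2).$$
Both $x$ and $Z=Yx$ lie in the invariant subspace $L^2(B)x$. Hence $E_M\alpha_{-t}(x)=\overline{A_t}\,x$ and $E_M\alpha_{-t}(Z)=\overline{B_t}\,x$.

Let $\phi_l$ be a copy of $\alpha_t$ on $M*W^*(Z_l)$, extended to fix the other $Z_j$. For $y\in M*W^*(Z_1,\dots,Z_{l-1})$, freeness and the last two identities give
$$\langle\phi_ly,x\rangle=A_t\langle y,x\rangle,\qquad\langle\phi_ly,Z_l\rangle=B_t\langle y,x\rangle.$$
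For $\theta=\phi_m\cdots\phi_1$ and $i,l\le m$, we obtain $\langle\theta x,Z_l\rangle=B_tA_t^{l-1}$ and
$$\langle\theta Z_i,Z_l\rangle=\begin{cases}0,&l<i,\\ \langle\alpha_tZ,Z\rangle,&l=i,\\ B_tA_t^{l-i-1}\overline{B_{-t}},&l>i.\end{cases}$$
Thus $W=m^{-1/2}(Z_1+\dots+Z_m)$ satisfies
$$|\langle\theta x,W\rangle|^2=mt^2+O_m(t^3),$$
$$\|\theta W-W\|_2^2=\|\alpha_tZ-Z\|_2^2+(m-1)t^2+O_m(t^3).$$

Choose $m\geq2$ with $m>\rho(m-1+9K^2)$, and then fix $t>0$ small. The automorphisms $\theta$ lie in $\mathcal G$. They tend to the identity on $M$ as $n\to\infty$, because $\|\theta u_g-u_g\|_2\le\sqrt2\,mt\|c_n(g)\|_2$. Conjugate by a rotation of $Z_1,\dots,Z_m$ taking $W$ to $Z_1$, and take a weak limit point. ∎

### 3.3. Amplification

**Lemma 3.3.** *For finite $F\subset M$ and $\eta>0$, some $\Psi\in\mathcal G$ moves each element of $F$ by less than $\eta$ and satisfies $\operatorname{dist}(\Psi Z_1,M)<\eta$.*

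*Proof.* Write $Z=Z_1$, and take $(\Phi,\xi)$, $\lambda$, $\mu$ from Lemma 3.2. Let $Q$ be the projection onto the closed span of $MZM+MZ^*M$.

**Step 1.** We may assume that
$$Q(\Phi Z-Z)=-\lambda Z,\qquad Q\xi=\mu Z.\tag{5}$$
Indeed, apply (4) with $\beta(Z)=a^*Zb^*$. Both $\Phi Z$ and $\xi$ are then transformed by the unitary $V(y)=a\beta(y)b$. It fixes $Z$, commutes with $Q$, and satisfies
$$V(u_gZu_h)=(au_ga^*)Z(b^*u_hb),\qquad V(u_gZ^*u_h)=(au_gb)Z^*(au_hb).$$
Since $\Gamma$ is icc, B. H. Neumann's lemma on coverings by cosets gives $\gamma_i$ with $\gamma_ig\gamma_i^{-1}\to\infty$ for every $g\ne e$. Take a weak limit point with $(a,b)=(u_{\gamma_i},1)$, and then another with $(a,b)=(1,u_{\gamma_i}^*)$. This gives (5), and $\Phi$ still fixes $Z_j$ for large $j$.

**Step 2.** Fix $\varepsilon\in(0,1)$. Let $\beta_i$ be the automorphism fixing $M$ that rotates the plane of $Z_1,Z_i$ so that
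$$\beta_i^{-1}Z=\varepsilon Z+\sqrt{1-\varepsilon^2}\,Z_i,$$
and exchanges $Z_j$ with $Z_{j+i}$ for $1<j<i$. Then $\beta_i$ converges weakly to $\bigoplus_d1\otimes(\varepsilon P)^{\otimes d}$, where $P$ projects onto $\operatorname{span}\{Z,Z^*\}$. For large $i$,
$$\beta_i\Phi\beta_i^{-1}Z=Z+\varepsilon\beta_i(\Phi Z-Z).$$
By (4) and (5), we obtain $(\Phi_\varepsilon,\xi_\varepsilon)\in\mathcal P$ with
$$\Phi_\varepsilon Z=qZ+O(\varepsilon^3),\qquad\xi_\varepsilon=\mu\varepsilon Z+O(\varepsilon^2),\qquad q=1-\lambda\varepsilon^2.$$
The errors are in $L^2$-norm. Since $\|\Phi_\varepsilon\|\le1$ and $|q|\le1$,
$$\langle\Phi_\varepsilon^j\xi_\varepsilon,Z\rangle=\mu\varepsilon q^j+O(\varepsilon^2+j\varepsilon^4).$$
With $N=\lfloor T/\varepsilon^2\rfloor$, it follows that
$$\lim_{\varepsilon\to0}\sum_{j=0}^{N-1}|\langle\Phi_\varepsilon^j\xi_\varepsilon,Z\rangle|^2=\frac{|\mu|^2}{2\operatorname{Re}\lambda}\big(1-e^{-2T\operatorname{Re}\lambda}\big).$$
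Fix $T$ large and then $\varepsilon$ small, so that the sum exceeds $\rho$.

**Step 3.** Let $(\theta_n,x_n)$ be a sequence defining $(\Phi_\varepsilon,\xi_\varepsilon)$, and put $\Theta=\theta_{n_1}\cdots\theta_{n_N}$. Take the iterated limit in which $n_N\to\infty$ first and $n_1\to\infty$ last. In this limit, $\Theta\to\mathrm{id}$ on $M$, the vectors $\Theta(x_{n_j})$ become orthonormal, and
$$\langle\Theta(x_{n_j}),Z\rangle\longrightarrow\langle\Phi_\varepsilon^{j-1}\xi_\varepsilon,Z\rangle.$$
By Bessel's inequality, suitable indices give $\|E_{\Theta(M)}Z\|_2^2>\rho$, with $\Theta$ moving $F$ by less than $\eta$. Take $\rho>1-\eta^2$ and $\Psi=\Theta^{-1}$. ∎

### 3.4. Conclusion

Fix $l$. For $i=1,\dots,l$ in turn, apply Lemma 3.3 in $M*W^*(Z_i,Z_{l+1},Z_{l+2},\dots)$, and extend the result by the identity on the remaining generators. This gives $\Psi_i\in\mathcal G$ and $y_i\in M$ with $\|\Psi_iZ_i-y_i\|_2<\eta$. We may require that $\Psi_i$ move $F\cup\{y_1,\dots,y_{i-1}\}$ by less than $\eta$. The product $\Psi_l\cdots\Psi_1$ then moves $F$ by less than $l\eta$, and takes $Z_1,\dots,Z_l$ to within $l\eta$ of $M$.

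Note that $\operatorname{dist}(ab,M)\le\|a\|\operatorname{dist}(b,M)+\|b\|\operatorname{dist}(a,M)$. Taking inverses, we therefore get $\Theta_n\in\mathcal G$ with
$$\Theta_n|_M\to\mathrm{id},\qquad\operatorname{dist}(y,\Theta_n(M))\to0\quad(y\in\mathcal M).$$

Let $\mathcal X$ be the closure of $\{\theta|_M:\theta\in\mathcal G\}$ in the Polish space of embeddings $M\to\mathcal M$. Each set $\{\pi\in\mathcal X:\operatorname{dist}(y,\pi(M))<\eta\}$ is open. It is dense, since for any $\theta\in\mathcal G$ it contains $\theta\Theta_n|_M$ for large $n$. By Baire's theorem, some $\pi\in\mathcal X$ has dense range and is therefore onto. It fixes $L_\omega(H)$. This proves Theorem B. ∎

A finitely supported unbounded cocycle on $\mathbb F_2$ recovers $L(\mathbb F_2)\cong L(\mathbb F_\infty)$. Each $L(\mathbb F_r)$, $1<r<\infty$, is an amplification of $L(\mathbb F_2)$ [D94, R94], and all finite amplifications of $L(\mathbb F_\infty)$ are isomorphic to it [R92]. So all the $L(\mathbb F_r)$ are isomorphic, as in [O].

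**Proposition 3.4.** *Let $\Gamma$ be finitely presented with $\beta_1^{(2)}(\Gamma)>0$. Let $d$ be the coboundary operator on $\ell^2$ one-cochains of its Cayley complex. Suppose that the von Neumann trace of $1_{(0,\lambda]}(|d|)$ is $O(\lambda^\alpha)$ for some $\alpha>2$. Then $\Gamma$ has an unbounded Sobolev cocycle.*

*Proof.* We may assume $d\ne0$ and $\alpha<4$. Let $P$ project onto the space $\ker d$ of cocycles. Some column of $P$ is not a coboundary, and so is unbounded.

Writing $\lambda=\|d\|\sin\varphi$, the function $(\sin n\varphi/(n\sin\varphi))^2$ is a polynomial $p_n(\lambda^2)$ with $\deg p_n<n$. It satisfies $p_n(0)=1$ and $0\le p_n(\lambda^2)\le\min(1,C(n\lambda)^{-2})$. Hence $\|P-p_n(d^*d)\|_2^2=O(n^{-\alpha})$. So the columns of $P$ have squared $\ell^2$-mass $O(n^{-\alpha})$ outside the ball of radius $n$, and their second moments are finite. ∎

## 4. Fuchsian groups

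**Theorem 4.1.** *Let $\Gamma$ be a cocompact Fuchsian group of signature $(g;m_1,\dots,m_k)$, and put $\Lambda=\mathbb F_{2g}*\mathbb Z/m_1*\cdots*\mathbb Z/m_k$. For every $\omega$,*
$$L_\omega(\Gamma)*L(\mathbb Z)\cong L(\Lambda).$$

Use the notation of §2 with $D=W^*(S)$, where $S$ is uniformly distributed on $[-\pi,\pi]$. Then $e^{iS}$ is a Haar unitary generating $D$. We will deform the generators of $\Gamma$ until the surface relator equals $e^{iS}$ instead of 1.

### 4.1. Connections

Choose $o\in\mathbb H^2$ with trivial stabilizer. Identify $x\in\Gamma$ with the **puncture** $xo$, and put $Y=\mathbb H^2\setminus\Gamma o$. A ball of radius $n$ contains at most $Ce^n$ punctures. Call a point **generic** if it lies on no geodesic through two punctures. Fix a unit tangent vector $v$ at $o$ whose geodesic contains no other puncture.

An **arc** is a piecewise geodesic path from a puncture $x$ to a puncture $x'$, with interior in $Y$, whose two ends lie along the directions $xv$ and $x'v$. Homotopy classes of arcs form a groupoid: these are tangential base points. Let $r_x$ be the small positive loop around $x$.

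The classes of arcs starting at $o$ form the orbifold fundamental group of $Y/\Gamma$, which is $\Lambda$. Write $\bar g\in\Gamma$ for the endpoint of $g\in\Lambda$. The product $gh$ is $g$ followed by the translate $\bar gh$. The kernel of $g\mapsto\bar g$ is $\pi_1(Y)$.

A **tail** is defined like an arc, but may arrive at its endpoint $z$ from any direction. Up to homotopy, it is an arc modulo right multiplication by powers of $r_z$.

A **connection** in a tracial algebra $\mathcal N\supset B$ is a multiplicative map $a$ from classes of arcs to unitaries of $\mathcal N$, such that $a(r_x)=e^{it_xS_x}$ for some real numbers $t_x$. For a tail $p$ ending at $z$, the element
$$S^a(p)=a(p)S_za(p)^*$$
is well defined. Call $a$ **free** if the family
$$\{S^a(\eta\cdot[y,z]):z\in\Gamma\}\tag{6}$$
is freely independent. Here $y$ is generic, $\eta$ is a path from a base point to $y$, and $[y,z]$ is the geodesic segment.

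This condition does not depend on the choices. Changing $\eta$ conjugates the whole family by one unitary. To change $y$, consider the finitely many punctures in a large disc, and move $y$ inside the disc across one geodesic through two of them at a time. At a crossing, the element attached to $z$ is conjugated by a product of exponentials of the elements attached to punctures between $y$ and $z$. Conjugating one member of a free family by a unitary in the algebra of the others preserves freeness. Apply this one puncture at a time, starting with the farthest.

The trivial connection $a\equiv1$ is free.

### 4.2. Twists

Let $\rho$ be a ray from a puncture $z$, whose full geodesic contains no other puncture and is not tangent to $zv$. Suppose that an arc $\gamma$ crosses $\rho$ transversally at $y_1,\dots,y_l$, in this order. Let $\epsilon_j=\pm1$ be the signs of the crossings, counterclockwise about $z$ being positive. Write $\gamma_y$ for the part of $\gamma$ up to $y$. For $h\in\mathbb R$, put
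$$a'(\gamma)=e^{ih\epsilon_1T_1}\cdots e^{ih\epsilon_lT_l}\,a(\gamma),\qquad T_j=S^a(\gamma_{y_j}\cdot[y_j,z]).\tag{7}$$

A homotopy only creates or cancels consecutive crossings with opposite signs and equal $T_j$. So $a'$ is homotopy invariant, and the formula shows that it is multiplicative. It is a connection, with $t_z$ increased by $h$ and the other $t_x$ unchanged.

**Twisting preserves freeness.** Take a generic point $y$ near $z$ on the ray opposite to $\rho$, and a short path $\eta$ from $z$ to $y$ that avoids $\rho$. No segment $[y,z']$ crosses $\rho$, so the family (6) is unchanged.

### 4.3. A path of free connections

Fix a finite symmetric generating set $X$ of $\Lambda$. Represent its elements by arcs none of whose pieces lies on a geodesic through two punctures. Let $\mathcal E=\{xs:x\in\Gamma,\ s\in X\}$ be the set of their translates. Constants below are uniform over $\mathcal E$.

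Let $\vartheta_z$ be the polar angle about $z$. For $\gamma\in\mathcal E$ starting at $x$, put
$$V_{\gamma,z}(a)=\frac1{2\pi}\int_\gamma S^a(\gamma_y\cdot[y,z])\,d\vartheta_z(y),\qquad V_\gamma^R(a)=\sum_{d(x,z)\le R}V_{\gamma,z}(a).$$
Here $d$ is hyperbolic distance. By a change of variables, $V_{\gamma,z}(a)$ is the average over rays from $z$ of the sum $\sum_j\epsilon_jT_j$ in (7). It is a finite real linear combination of elements $S^a(p)$.

Along $\gamma$ we have $|d\vartheta_z|\le Ce^{-d(y,z)}|dy|$. Indeed, $|\nabla\vartheta_z|=1/\sinh d(y,z)$, and $\gamma$ is radial near its ends. If $a$ is free, we may apply (1) under the integral. For every finite set $E$ of punctures at distance greater than $R$ from $x$, this gives
$$\|V_\gamma^R(a)\|\le C,\qquad\Big\|\sum_{z\in E}V_{\gamma,z}(a)\Big\|\le Ce^{-R/2}.\tag{8}$$

**Lemma 4.2.** *In a tracial ultrapower $\mathcal N$ of $B$ there are free connections $a_t$, $0\le t\le1$, with $a_0\equiv1$ and $a_t(r_x)=e^{itS_x}$. They are norm-Lipschitz in $t$, uniformly on $\mathcal E$, and for all $\gamma\in\mathcal E$ and $R\geq1$,*
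$$\Big\|a_t(\gamma)-a_{t_0}(\gamma)-i\int_{t_0}^tV_\gamma^R(a_\sigma)a_\sigma(\gamma)\,d\sigma\Big\|\le Ce^{-R/2}.\tag{9}$$

*Proof.* Exhaust the punctures and $\mathcal E$ by finite sets $E_n$ and $\mathcal E_n$. For $z\in E_n$, the signs and tail classes of the crossings with arcs of $\mathcal E_n$ are piecewise constant functions of the ray. So the average over rays from $z$ is a finite convex combination, with weights $w_\rho$, simultaneously for all these arcs.

Let one step consist of twisting successively along all the chosen rays, for all $z\in E_n$, with $h=w_\rho/N$. Starting from the trivial connection, $j$ steps give a free connection $a^{n,j}$ with $t_z=j/N$ on $E_n$. Only finitely many tails and crossings are involved, so (7) gives, for $\gamma\in\mathcal E_n$,
$$a^{n,j+1}(\gamma)-a^{n,j}(\gamma)=\frac iN\sum_{z\in E_n}V_{\gamma,z}(a^{n,j})\,a^{n,j}(\gamma)+O_n(N^{-2}).$$
Choose $N=N_n\ge n$ so that the error is at most $1/(nN)$.

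Let $a_t$ be the ultralimit of $a^{n,\lfloor tN_n\rfloor}$. Freeness and the connection identities pass to the limit. By (8), the Lipschitz bound holds, and
$$\|a_{t+h}(\gamma)-a_t(\gamma)-ihV_\gamma^R(a_t)a_t(\gamma)\|\le Che^{-R/2}+C_Rh^2\qquad(h>0).$$
Summing over fine partitions gives (9). ∎

### 4.4. Stability

Let $b=(b(\gamma))_{\gamma\in\mathcal E}$ be any family of unitaries of $\mathcal N$, not necessarily coming from a connection. For each class of tails $p$ from $o$, choose a word in $X$ representing it, and use the translated words for the translates of $p$. Multiplying the values of $b$ along these words defines $S^b(p)$, and hence $V_\gamma^R(b)$. For connections, this agrees with the earlier definition.

**Lemma 4.3.** *The words can be chosen so that, for every free connection $a$, every unitary family $b$ and every $R\ge1$,*
$$\|V_\gamma^R(a)-V_\gamma^R(b)\|\le CR\,\|a-b\|_\infty,$$
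*where $\|\cdot\|_\infty$ is the supremum of the operator norm over $\mathcal E$.*

*Proof.* By translation, assume that $\gamma$ starts at $o$.

**Choice of words.** The Delaunay tessellation of $\Gamma o$ is $\Gamma$-invariant. Its faces are compact convex polygons of diameter at most some $D_0$, and its vertices are the punctures. Lift it to the universal cover of $Y$. The dual graph is a locally finite tree, on which $\Lambda$ acts properly with finite quotient. Root it at the face $f_0$ containing the initial direction $v$.

A tail $p$ from $o$ determines an ideal vertex of the lifted tessellation. The faces at that vertex form a line in the tree. Let $f(p)$ be the one nearest to $f_0$. Write $f\le p$ if $f$ lies on the tree path from $f_0$ to $f(p)$.

Choose $g_f\in\Lambda$, with $g_{f_0}=1$, so that the faces $g_f^{-1}f$ lie in a finite set. The elements $g_f^{-1}g_{f'}$ for adjacent faces, and the tails $g_{f(p)}^{-1}p$, then range over finite sets. Fix words for them. Concatenating along the path from $f_0$ to $f(p)$ gives the word for $p$.

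**Telescoping.** Replace $a$ by $b$ one step at a time, starting at the root. The substitution at a face $f$ is common to all $p\ge f$, and the later factors are still those of $a$. For finitely supported coefficients $k(p)$, this gives
$$\Big\|\sum_pk(p)\big(S^a(p)-S^b(p)\big)\Big\|\le C\|a-b\|_\infty\Big(\sum_f\Big\|\sum_{p\ge f}k(p)S^a(p)\Big\|+\sum_p|k(p)|\Big).\tag{10}$$

Apply this to the integrand of $V_\gamma^R$ at a generic point $y\in\gamma$. The tails are $p_z=\gamma_y\cdot[y,z]$ with $d(o,z)\le R$, and $|k(p_z)|\le Ce^{-d(y,z)}$. Hence $\sum|k(p)|\le CR$. By freeness and (1), it remains to prove
$$\sum_f\Big(\sum_{z:\,p_z\ge f}e^{-2d(y,z)}\Big)^{1/2}\le CR.\tag{11}$$

**Counting faces.** Every $f\le p_z$ is met by the lift of $p_z$. The finitely many faces met by the lift of $\gamma$ contribute $O(1)$. Among the other faces met by the lifted segments $[y,z]$, let $\mathcal F_n$ consist of those whose projection is at distance in $[n,n+1)$ from $y$. Only $n\le R+C$ occur, and each segment meets boundedly many faces of $\mathcal F_n$.

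We claim that $|\mathcal F_n|\le Ce^n$. At most $Ce^n$ directions from $y$ point to punctures within distance $n+1+2D_0$. Between two consecutive such directions, all rays cross the same edges among those meeting the ball of radius $n+1+D_0$. They therefore meet the same members of $\mathcal F_n$. This proves the claim.

If $p_z\ge f$ and $f\in\mathcal F_n$, then $d(y,z)\ge n$. By Cauchy–Schwarz, the contribution of $\mathcal F_n$ to (11) is at most
$$|\mathcal F_n|^{1/2}\Big(C\sum_{d(y,z)\ge n}e^{-2d(y,z)}\Big)^{1/2}\le C.$$
This proves (11). Integrate (10) over $y\in\gamma$ to finish. ∎

### 4.5. Proof of Theorem 4.1

Fix $t_0\in[0,1]$. In $\ell^\infty(\mathcal E,\mathcal N)$, solve the polynomial differential equation
$$\dot b(\gamma)=iV_\gamma^R(b)\,b(\gamma),\qquad b_{t_0}=a_{t_0}|_{\mathcal E}.\tag{12}$$
Since $V_\gamma^R$ is self-adjoint, the solution $b_t^R$ stays unitary and exists for all time. By (8), (9), Lemma 4.3 and Gronwall's inequality,
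$$\|a_t-b_t^R\|_\infty\le Ce^{-R/2+C_1R|t-t_0|}.$$
So $b_t^R\to a_t$ as $R\to\infty$ whenever $|t-t_0|<1/(2C_1)$. The constant $C_1$ is independent of $t_0$.

Call a family **equivariant** if it takes values in $B$ and $b(x\gamma)=u_xb(\gamma)u_x^*$. Equation (12) preserves this property, and $a_0$ has it. After finitely many time steps, we conclude that every $a_t$ is equivariant. Hence
$$U_g(t)=a_t(g)u_{\bar g}\in M*D\qquad(g\in\Lambda)$$
is a projective representation of $\Lambda$, with cocycle $\omega(\bar g,\bar h)$.

For an equivariant family $b$, put $U_s=b(s)u_{\bar s}$. Then $S^b(p)=U_pSU_p^*$, where $U_p$ is the chosen word in the $U_s$. So (12) is a polynomial equation in the $U_s$, their adjoints and $S$. Its solution stays in $C^*(U_s(t_0),S:s\in X)$. Letting $R\to\infty$, and then exchanging $t$ and $t_0$, shows that $C^*(U_s(t),S:s\in X)$ is independent of $t$. At $t=0$ it generates $M*D$. Since $U_{r_o}(1)=e^{iS}$ generates $D$, the unitaries $U_g(1)$ generate $M*D$.

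It remains to compute their traces. If $\bar g\ne e$, then $U_g(1)\in Bu_{\bar g}$ has trace zero. The kernel $\pi_1(Y)$ is freely generated by the loops along the tails in (6). Their images are the exponentials $\exp(iS^{a_1}(\eta\cdot[y,z]))$, which are free Haar unitaries. Thus $\tau(U_g(1))=0$ for every $g\ne1$.

Therefore $M*D$ is a twisted group von Neumann algebra of $\Lambda$. Since $\Lambda$ is a free product of cyclic groups, $H^2(\Lambda,\mathbb T)=0$, and $M*D\cong L(\Lambda)$. ∎

### 4.6. Proof of Theorem A

By [D93], a nonamenable free product of finitely many cyclic groups has an interpolated free group factor as its von Neumann algebra. By §3.4 this is $L(\mathbb F_\infty)$. Grouping the factors in threes gives the same result for infinitely many cyclic groups. These groups have no nontrivial twists, so this covers all non-cocompact $\Gamma$.

Let $\Gamma$ be cocompact, acting on the unit disc. It is finitely generated, nonamenable and icc. Put $\varphi(y)=\operatorname{Re}(y^{-1}\cdot0)$ and $c(g)=g\varphi-\varphi$. Then
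$$|c(g)(y)|\le|y^{-1}g\cdot0-y^{-1}\cdot0|\le C_ge^{-d(0,\,y\cdot0)}.$$
Orbit growth is $O(e^n)$, and word length is comparable to hyperbolic distance. So $c$ is a Sobolev cocycle. If it were bounded, $\varphi$ would be a constant plus an $\ell^2$ function. This is impossible, because the orbit accumulates on the whole circle. Theorems B and 4.1 now give
$$L_\omega(\Gamma)\cong L_\omega(\Gamma)*L(\mathbb F_\infty)\cong L(\Lambda)*L(\mathbb F_\infty)\cong L(\mathbb F_\infty).$$

Finally, $\mathcal A_t$ is an amplification of a twisted group factor of $\Gamma$, and is finite exactly when the covolume is finite [R98, NR]. The last assertion follows from [R92]. ∎

## 5. Proof of Theorem C

### 5.1. Group-theoretic preparation

Say that a torsion-free group has **property (F)** if centralizers of nontrivial elements are abelian and malnormal, and any two noncommuting elements have powers that freely generate a free group. Limit groups and torsion-free hyperbolic groups have (F). Both classes are closed under free products with $\mathbb Z$, and (F) passes to subgroups. Call $w\ne1$ **maximal** if it generates its own centralizer.

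Call a group **standard** if it is the last term of a chain $G_0<\dots<G_m$ of the following form. The first term is $G_0=P_1*\cdots*P_k*F$, where the $P_i$ are noncyclic finitely generated free abelian groups and $F$ is free of finite rank. The later terms are
$$G_j=\langle G_{j-1},t_j\mid t_jw_jt_j^{-1}=v_j\rangle,$$
where $w_j$ is maximal in $G_{j-1}$, and $v_j$ is not conjugate in $G_{j-1}$ into $\langle w_j\rangle$. Free products of standard groups are standard.

**Lemma 5.1.**

1. *If $G$ has (F) and a cyclic hierarchy, then $G*\mathbb F_n$ is standard for some $n$.*
2. *In a standard group with (F), every noncyclic abelian subgroup is conjugate into some $P_i$.*

*Proof.* (1) Induct on the hierarchy. Trivial edge groups give free products.

Suppose $G=A*_{w=v}A'$. One of $w,v$ is maximal in its vertex group, since otherwise the centralizer of $w$ in $G$ is nonabelian. Say it is $w$. Then $G*\mathbb Z\cong\langle A*A',t\mid twt^{-1}=v\rangle$ is an extension of the required form.

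Suppose $G=\langle A,t\mid twt^{-1}=v\rangle$. For the same reason we may assume that $w$ is maximal in $A$. If $v$ is not conjugate into $\langle w\rangle$, we are done. Otherwise, changing $t$, we have $twt^{-1}=w^l$. Malnormality forces $l=1$. So $G=A*_{\langle w\rangle}\mathbb Z^2$, which is the previous case.

(2) In the Bass–Serre tree of the last extension, each edge has one end at which its stabilizer is a conjugate of $\langle w_m\rangle$. That stabilizer meets the other edge stabilizers at this end trivially. So a nontrivial element fixes a subtree of diameter at most 2. An abelian subgroup therefore either acts freely, and is cyclic, or fixes a vertex. Induct, using Kurosh's theorem for $G_0$. ∎

### 5.2. Cocycles with prescribed values

In this subsection $G=G_m$ is standard and has (F). A unitary representation is **tempered** if it is weakly contained in the regular representation. We use two facts.

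**(I)** *In a tempered representation, if $a\xi=\xi$, $b\zeta=\zeta$ and $[a,b]\ne1$, then $\xi\perp\zeta$.*

Replace $a,b$ by powers that are free. The elements $b^na^n$, $n\ge1$, are then free. By (1),
$$N|\langle\xi,\zeta\rangle|=\Big|\sum_{n=1}^N\langle b^na^n\xi,\zeta\rangle\Big|\le3\sqrt N\,\|\xi\|\|\zeta\|,$$
which proves (I). In particular, a nonzero vector $\xi$ fixed by a maximal element $w$ generates a copy of $\ell^2(G/\langle w\rangle)$. This copy is orthogonal to all vectors fixed by an element not conjugate into $\langle w\rangle$.

**(II)** *If a matrix $A$ over $\mathbb CG$ has dense range in every tempered representation, then $AA^*$ is invertible over $C_r^*(G)$.*

Otherwise some state vanishes on $AA^*$, and its GNS representation contains a nonzero vector killed by $A^*$.

Call a cocycle **admissible** if its restriction to each $P_i$ is a coboundary. Present $G$ as the quotient of $\widehat G=G_0*\langle t_1\rangle*\cdots*\langle t_m\rangle$ by the relators $r_j=t_jw_jt_j^{-1}v_j^{-1}$. In a representation of $G$, choose a vector $\eta_i$ for each $P_i$, and a vector $\eta_t$ for each generator of $F$ and each stable letter. These define a cocycle on $\widehat G$ by
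$$c_\eta(p)=(1-p)\eta_i\quad(p\in P_i),\qquad c_\eta(t)=\eta_t.$$
The map $J\eta=(c_\eta(r_j))_j$ is a matrix over $\mathbb ZG$. Its kernel gives exactly the admissible cocycles on $G$.

**Lemma 5.2.** *In every tempered representation of $G$:*

*(a) $J$ is surjective.*

*(b) If $z$ is maximal and $z\xi=\xi\ne0$, there is an admissible cocycle $c$ into $\overline{\operatorname{span}}\,G\xi$ with $\langle c(z),\xi\rangle\ne0$.*

*Proof.* Induct on $m$. For $m=0$, part (a) is empty. The group acts on a tree with trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates of the $P_i$. The element $z$ is hyperbolic. Choose a vertex $x$ and an oriented edge $e$ on its axis. Let $c(g)=\sum\pm h\xi$, summed with orientation signs over the edges $he$ on the path $[x,gx]$. This is an admissible cocycle, and $\langle c(z),\xi\rangle=\pm\|\xi\|^2$ by (I).

For the inductive step, write $G'=G_{m-1}$ and omit the index $m$ from $t,w,v$. We have
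$$c_\eta(r_m)=(1-v)\eta_t+tc_\eta(w)-c_\eta(v).$$
Consider an identity
$$\sum_j\langle c_\eta(r_j),\zeta_j\rangle=\langle c_\eta(z),\xi\rangle\qquad\text{for all }\eta.\tag{13}$$

*Claim.* Suppose that either $\xi=0$, or $z\in G'$ fixes $\xi$ and is not conjugate in $G'$ into $\langle w\rangle$. Then (13) implies $\zeta_m=0$.

Varying $\eta_t$ alone gives $v\zeta_m=\zeta_m$, so $w$ fixes $t^{-1}\zeta_m$. If this vector is nonzero, (b) for $G'$ gives an admissible cocycle $c$ into $\overline{\operatorname{span}}\,G't^{-1}\zeta_m$ with $\langle c(w),t^{-1}\zeta_m\rangle\ne0$. By (I), its values are orthogonal to $\zeta_m$ and to $\xi$. Substituting it into (13), with $\eta_t=0$, gives a contradiction. This proves the claim.

For (a), take $\xi=0$. The claim and the inductive hypothesis show that $J^*$ is injective. Now apply (II).

For (b), work in $\overline{\operatorname{span}}\,G\xi\cong\ell^2(G/\langle z\rangle)$. The assertion is invariant under replacing $(z,\xi)$ by $(gzg^{-1},g\xi)$. If it fails, then by (a) an identity (13) holds.

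Suppose that $z$ is elliptic in the Bass–Serre tree of the last extension. Conjugate it into $G'$. If it is then conjugate into $\langle w\rangle$, maximality lets us conjugate it further to $v^{\pm1}$. The claim gives $\zeta_m=0$, and (13) contradicts (b) for $G'$.

Suppose that $z$ is hyperbolic, and take it cyclically reduced. When only $\eta_t$ is nonzero, we have $c_\eta(z)=\sum_i\pm h_i\eta_t$. Here the cosets $h_i\langle v\rangle$ are the edges of a fundamental segment of the axis. Thus (13) gives
$$\sum_i\pm h_i^{-1}\xi=(1-v^{-1})\zeta_m.$$
The double cosets $\langle z\rangle h_i\langle v\rangle$ are distinct. So, on some $\langle v\rangle$-orbit in $G/\langle z\rangle$, the left side is nonzero at exactly one point. Such a function is not in $(1-v^{-1})\ell^2$, whether the orbit is finite or infinite. ∎

**Lemma 5.3.** *Let $w\in G$ be maximal. There is a Sobolev cocycle with values in $C_r^*(G)$ and $c(w)=\delta_e$. Given $v$ not conjugate into $\langle w\rangle$, we may also require that $c(v)=(1-v)\eta_0$ for some $\eta_0\in\ell^2_{\mathbb R}G$.*

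*Proof.* If $v$ is conjugate into some $P_i$, the last condition is automatic for admissible cocycles. In that case, or if no $v$ is given, omit the third component below. Otherwise, by Lemma 5.1(2), we may replace $v$ by a maximal root. Consider the matrix
$$A(\eta,\eta_0)=\big(J\eta,\ c_\eta(w),\ c_\eta(v)-(1-v)\eta_0\big).$$

Let $(\zeta,\xi,\xi')$ be orthogonal to its range in a tempered representation. Varying $\eta_0$ gives $v\xi'=\xi'$. Testing on coboundaries gives $w\xi=\xi$. Lemma 5.2(b) and (I) then give $\xi=0$, and next $\xi'=0$. Part (a) gives $\zeta=0$.

By (II), $A$ has the right inverse $A^*(AA^*)^{-1}$. This is a geometrically convergent Neumann series of real matrices whose supports grow linearly. So its entries have exponentially decaying $\ell^2$-tails. Apply it to $(0,\delta_e,0)$. ∎

### 5.3. Removing the relations

Let $G,w,v,c$ be as in Lemma 5.3. Put $N=L(G*\langle\kappa\rangle)$, and write $u_\kappa=e^{iS}$ with $S$ uniform on $[-\pi,\pi]$. The derivation of Proposition 2.1 satisfies
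$$\delta(u_w)=iSu_w,\qquad\delta(u_v)=i[S(\eta_0),u_v].$$
Let $U_t$ solve $\dot U_t=i\alpha_t(S(\eta_0))U_t$ with $U_0=1$. Then $\alpha=\alpha_1$ and $U=U_1$ satisfy
$$\alpha(u_w)=u_{\kappa w},\qquad\alpha(u_v)=Uu_vU^*.\tag{14}$$

Put $G^+=\langle G,t\mid twt^{-1}=v\rangle$ and
$$G^\sharp=\langle G,\kappa,t\mid t\kappa wt^{-1}=v\rangle\cong G*\langle t\rangle.$$
By Britton's lemma, the trace on $L(G^+*\langle\kappa\rangle)$ is determined by its restriction to $N$ and its vanishing on reduced words containing $u_t^{\pm1}$. Here a word with coefficients in $N$ is reduced if $y\perp W^*(u_w)$ in each subword $u_tyu_t^*$, and $y\perp W^*(u_v)$ in each subword $u_t^*yu_t$.

By (14), the substitutions $y\mapsto\alpha(y)$ and $u_t\mapsto Uu_t$ respect the HNN relation and take reduced words to reduced words of $L(G^\sharp)$. Their images generate $L(G^\sharp)$. Hence
$$L(G^+*\mathbb Z)\cong L(G*\mathbb Z).$$
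Since $L(P_i)\cong L(\mathbb Z)$, induction gives, for every standard group $G$ with (F),
$$L(G)*L(\mathbb F_\infty)\cong L(G_0)*L(\mathbb F_\infty)\cong L(\mathbb F_\infty).\tag{15}$$

### 5.4. Conclusion

Let $G$ be as in Theorem C. It is nonamenable and icc. By Lemma 5.1, some $G*\mathbb F_n$ is standard, so (15) holds for $G$.

The group $G$ contains a maximal element. This is clear in the hyperbolic case. In the limit group case, map $G$ onto $\mathbb F_2$ and then onto $\mathbb Z^2$, and extend trivially to $G*\mathbb F_n$. The $P_i$ have cyclic images. An element of $G$ whose image avoids these finitely many cyclic subgroups has cyclic centralizer, by Lemma 5.1(2).

Let $w\in G$ be any maximal element. Apply Lemma 5.3 in $G*\mathbb F_n$, restrict the cocycle to $G$, and project onto $\ell^2G$. This gives a Sobolev cocycle $c$ on $G$, with values in $L(G)$ and $c(w)=\delta_e$. The Sobolev cocycle
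$$c'(g)=(g-1)-c(g)(w-1)$$
vanishes on $w$.

Suppose that $c'$ is bounded. Then it is the coboundary of a $w$-invariant $\ell^2$ vector, and so is zero. Thus $g-1=c(g)(w-1)$ for all $g$. Almost invariant unit vectors for $\langle w\rangle$ in $\ell^2G$ are then almost invariant for $G$, contradicting nonamenability.

So $c'$ is unbounded, and Theorem B gives an isomorphism $L(G)\to L(G)*L(\mathbb F_\infty)$ fixing $u_w$. With (15), this proves $L(G)\cong L(\mathbb F_\infty)$.

Finally, let $\kappa$ be one of the free generators of $\mathbb F_\infty$. The flow of $c$ takes $u_w$ to $u_{\kappa w}$. The subgroup $\langle\kappa w\rangle$ is a free factor of $G*\mathbb F_\infty$, with complement isomorphic to $G*\mathbb F_\infty$. Pulling back this decomposition gives $L(G)=W^*(u_w)*Q$ with $Q\cong L(\mathbb F_\infty)$. ∎
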